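# Regularity and blow-up for Maxwell–Stefan diffusion beyond the affine Darken class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bothe recently proved large-data global strong solvability of Maxwell–Stefan diffusion for additive, constant ternary, and affine Darken frictions. We prove it for a larger class, the frictions of Loewner type, and for all laws uniformly close to such a law. Reactions, vanishing concentrations and measurable data are allowed, and every weak solution is classical for positive times. We also show that the theorem fails for general Darken laws. In every dimension, a ternary mixture with smooth positive tracer diffusivities can blow up in finite time from smooth positive data. Among linear classes of tracer diffusivities containing the equal-diffusivity direction, exactly the affine ones are globally regular.

## 1. Results

### 1.1 The system

Let $N\ge2$ and $n\ge1$, and put
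$$\mathcal S=\mathcal S_N=\{u\in[0,1]^N:\textstyle\sum u_i=1\},\qquad E=E_N=\{q\in\mathbb R^N:\sum q_i=0\}.$$
An *array* is a family of numbers $f_{ik}=f_{ki}>0$, $i\ne k$. A *law* is a continuous array-valued function on $\mathcal S$. Throughout, $\Omega\subset\mathbb R^n$ is bounded, connected and of class $C^{2+\alpha}$, $0<\alpha<1$. We study
$$\partial_tu+\operatorname{div}j=r(u),\qquad \sum_i j_i=0,\qquad -\nabla u_i=\sum_{k\ne i}f_{ik}(u)(u_kj_i-u_ij_k),\tag{1}$$
with zero flux on $\partial\Omega$. The reaction $r\in C^2(\mathcal S;E)$ satisfies $r_i\ge0$ on $\{u_i=0\}$.

The last two relations determine $j=-A(u)\nabla u$, with $A(u):E\to E$ linear (Lemma 1). The *Darken law* with tracer diffusivities $d_i(u)>0$ is $1/f_{ik}=d_id_k\sum_l u_l/d_l$. By [1, Proposition 2.1], it has
$$A(u)q=\sum_k d_k(u)\,q_k(\mathbf e_k-u),\tag{2}$$
where $\mathbf e_k$ are the vertices of $\mathcal S$.

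A *weak solution* is an $\mathcal S$-valued $u\in C([0,T);L^2)\cap L^2_{\rm loc}([0,T);H^1)$ satisfying $\partial_tu=\operatorname{div}(A(u)\nabla u)+r(u)$ against all test functions in $H^1(\Omega)$.

Fix $p>n+2$ and let $X_p=\{u\in B^{2-2/p}_{p,p}(\Omega):\partial_\nu u=0\}$. A *strong solution* is one in $W^{1,p}_tL^p_x\cap L^p_tW^{2,p}_x\cap C_tX_p$ on compact time intervals.

### 1.2 Previous results

For constant arrays, global weak solutions exist [6], are partially regular [5], and satisfy weak–strong uniqueness [7]. Local strong solutions are constructed in [8].

The best large-data regularity results I know are due to Bothe. For $r=0$ he obtains global strong solutions for:

- additive frictions $f_{ik}=g_i+g_k$ with distinct $g_i>0$, and strictly positive data in $X_p$ [2];
- constant ternary frictions, and nonnegative data in $X_p$ [3];
- affine Darken laws $d_i=\sigma(u)+\tau(u)\delta_i$ with distinct $\delta_i$, as well as constant multiplicative frictions, and strictly positive data in $X_p$ [1].

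His later paper [4] treats a ternary Darcy model for restricted classes of data. General Darken laws are left open in [1].

### 1.3 New results

Let $I\subset\{1,\dots,N\}$. An array *has nodes* $a\in\mathbb R^I$ if there is $b\in\mathbb R^I$ with
$$f_{ik}(a_i-a_k)=b_i-b_k\qquad(i\ne k\text{ in }I).\tag{3}$$

**Definition.** A law is of *Loewner type* if, for each $I$ with $|I|\ge2$, there is a nonconstant $a\in\mathbb R^I$ such that every array $f(u)$, $u\in\mathcal S$, has nodes $a$.

The basic examples are the positive divided differences
$$f_{ik}(u)=\frac{b_i(u)-b_k(u)}{a_i-a_k},\tag{4}$$
with fixed distinct $a_i$ and arbitrary continuous functions $b_i$. The definition also covers all the cases listed above.

- *Additive frictions.* Take $a=g$ and $b_i=g_i^2$.
- *Multiplicative frictions $g_ig_k$.* Take $a_i=1/g_i$ and $b=-g$.
- *Affine Darken laws.* Take $a=\delta$. Where $\tau\ne0$, take $b_i=-(\tau d_i\sum_lu_l/d_l)^{-1}$. Where $\tau=0$, all $f_{ik}$ are equal and (3) is trivial.
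- *Constant ternary arrays.* Solvability of (3) is one linear condition on $a\in\mathbb R^3$, so it has a nonconstant solution.

Repeated parameters are allowed in the first three cases. If $g$ or $\delta$ is constant on $I$, then all frictions within $I$ are equal and any $a$ works.

**Theorem A.** Let $f^0$ be a law of Loewner type. There is $\varepsilon=\varepsilon(n,f^0)>0$ such that the following holds for every $C^2$ law $f$ with $\|f-f^0\|_\infty\le\varepsilon$, and for every $\Omega$ and $r$.

**(a)** Every weak solution on $[0,T)$ is classical for $t>0$. It satisfies
$$\|\nabla^ku(t)\|_\infty\le C\min\{t,1\}^{-k/2}\quad(k=1,2),\qquad \|u\|_{C^{1+\beta/2,2+\beta}([t_0,T)\times\overline\Omega)}\le C_{t_0}\quad(t_0>0).$$
The constants and the exponent $\beta>0$ do not depend on $u$ or $T$.

**(b)** Every measurable $u^0:\Omega\to\mathcal S$ is the initial value of a global weak solution. If $u^0$ is Hölder continuous, the weak solution is unique. If $u^0\in X_p$, it is a global strong solution.

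**(c)** If $u_i^0\not\equiv0$, then $u_i>0$ on $(0,\infty)\times\overline\Omega$. If $r=0$ and $\bar u$ is the mean of $u^0$, then $\|u(t)-\bar u\|_{C^2}\le Ce^{-ct}$ for $t\ge1$, with $c,C>0$ independent of the solution.

Theorem A contains the main global theorems of [1], [2] and [3], and enlarges the coefficient class in three ways.

- Formula (4) has $N-1$ free functions, whereas the affine Darken class has two.
- The constant arrays (4) are the slopes of the lines joining $N$ points in the plane. They have $2N-3$ parameters, whereas the additive and multiplicative families have $N$. They include additive *diffusivities*, $1/f_{ik}=g_i+g_k$.
- For every $N$, the theorem covers an *open* set of constant arrays, with unbounded contrast. For $N\ge4$, the constant arrays in [1, 2] form a null set.

The second result shows that some structural hypothesis is necessary.

**Theorem B.** Let $n\ge1$, $N\ge3$, $\eta>0$ and $r=0$. There is a Darken law with positive $d_i\in C^\infty(\mathcal S)$ and
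$$\max_i d_i(u)\le(1+\eta)\min_i d_i(u)\qquad(u\in\mathcal S)$$
that has the following property. For every $\Omega$ and $x_0\in\Omega$, there is a smooth strictly positive datum, constant near $\partial\Omega$, whose strong solution has a finite maximal time $T$. The solution stays in a compact subset of the open simplex. The value $u(t,x_0)$ has no limit as $t\uparrow T$, and
$$\liminf_{t\uparrow T}\sqrt{T-t}\,\|\nabla u(t)\|_\infty>0 .$$

Laws with all $d_i(u)$ equal are of Loewner type. So $\varepsilon$ in Theorem A cannot be replaced by a relative tolerance independent of $f^0$.

**Corollary C.** Let $r=0$, and let $V\subset\mathbb R^N$ be a linear subspace containing $\mathbf 1=(1,\dots,1)$. The following are equivalent:

1. Every smooth positive Darken law with $d(\mathcal S)\subset V$ has global strong solutions for all $\mathcal S$-valued data in $X_p$.
2. $\dim V\le2$.

Global regularity for *all* constant arrays with $N\ge4$ is not settled here. Neither is uniqueness for merely measurable data.

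**Sources of ideas.** The root coordinates and entropy-stabilized truncations are Bothe's [1, 2]. The shifted entropy and the reduction to ancient solutions appear in [4], and a related modified entropy appears in [5]. Relation (3) is Manakov's condition for the integrable rigid body [12]. The small-excess argument is classical [13]. Self-similar blow-up for general parabolic systems was constructed in [9, 10], and the complex spiral ansatz comes from Mooney's linear examples [11]. Those systems are not of Maxwell–Stefan form.

The proofs in [1–3] keep the solution in an invariant rectangle away from $\partial\mathcal S$. That tool is unavailable for perturbed laws and for reactions. We work on the closed simplex, where roots can collide, and make the roots constant one at a time by rescaling.

## 2. Algebraic preliminaries

For an array $f$ and $w,q\in\mathbb R^N$, put $(B_f(w)q)_i=\sum_{k\ne i}f_{ik}(w_kq_i-w_iq_k)$. This vector lies in $E$.

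**Lemma 1.** Let $0<f_*\le f^*$. There are $\kappa_0,c,C>0$ such that $H(u)=\sum_i(u_i+\kappa_0)\log(u_i+\kappa_0)$ has the following property. For every $u\in\mathcal S$ and every array with entries in $[f_*,f^*]$, the inverse $A=A_f(u)=(B_f(u)|_E)^{-1}$ exists, $|A|\le C$, and
$$D^2H(u)[q,Aq]\ge c|q|^2\qquad(q\in E).\tag{5}$$

*Proof.* Let $\kappa_0\le1$, $w=u+\kappa_0\mathbf 1$, and $\|\xi\|_w^2=\sum\xi_i^2/w_i$. For $\xi\in E$,
$$D^2H(u)[\xi,B_f(w)\xi]=\sum_{i<k}f_{ik}w_iw_k\Big(\frac{\xi_i}{w_i}-\frac{\xi_k}{w_k}\Big)^2\ge f_*\Big(\sum_iw_i\Big)\|\xi\|_w^2\ge f_*\|\xi\|_w^2 .$$
We have $B_f(u)=B_f(w)-\kappa_0B_f(\mathbf 1)$ and $\kappa_0\le w_i\le2$. Hence $\|\kappa_0B_f(\mathbf 1)\xi\|_w\le C\sqrt{\kappa_0}\,\|\xi\|_w$. For small $\kappa_0$ this gives $D^2H(u)[\xi,B_f(u)\xi]\ge f_*|\xi|^2/4$. So $B_f(u)|_E$ has a bounded inverse, and (5) follows on taking $\xi=Aq$. ∎

By (5), the eigenvalues of $A$ have real parts bounded below by a positive constant.

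We will use the following chain rule. Suppose $\partial_tv=\operatorname{div}F+g$, with $v,g$ bounded and $\nabla v,F\in L^2_{\rm loc}$. If $\Psi$ is $C^2$ on a compact convex set containing the range of $v$, then
$$\partial_t\Psi(v)=\operatorname{div}(D\Psi(v)[F])-D^2\Psi(v)[\nabla v,F]+D\Psi(v)[g].\tag{6}$$
To prove it, mollify in space and time. The mollified $\nabla v$ and $F$ converge in $L^2_{\rm loc}$, and the derivatives of $\Psi$ converge boundedly almost everywhere.

Put $H(u|\bar u)=H(u)-H(\bar u)-DH(\bar u)[u-\bar u]$. This is comparable to $|u-\bar u|^2$ on $\mathcal S\times\mathcal S$. Suppose $\partial_tu=\operatorname{div}F+g$ with $|F-A(u)\nabla u|\le\epsilon|\nabla u|$ and $\epsilon$ small. For constant $\bar u\in\mathcal S$ and a cutoff $\varphi$, (5) and (6) give
$$\frac d{dt}\int\varphi^2H(u|\bar u)+c\int\varphi^2|\nabla u|^2\le C\int(|\nabla\varphi|^2+|\varphi\varphi_t|)|u-\bar u|^2+C\int\varphi^2|g||u-\bar u| .\tag{7}$$

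### Roots on the closed simplex

Fix $K\ge2$ and $a_1<\dots<a_K$. For $q\in\mathbb R^K$ put
$$P_q(s)=\sum_iq_i\prod_{k\ne i}(a_k-s).$$
By Lagrange interpolation, this identifies $E_K$ with the polynomials of degree at most $K-2$. For interior $v\in\mathcal S_K$, the signs of $P_v(a_i)$ alternate. Hence, by continuity, every $v\in\mathcal S_K$ satisfies
$$P_v(s)=\prod_{l=1}^{K-1}(z_l-s),\qquad a_l\le z_l\le a_{l+1}.$$
The map $v\mapsto(z_l)$ is a homeomorphism onto this closed box. Its inverse is $v_i=\prod_l(z_l-a_i)/\prod_{k\ne i}(a_k-a_i)$.

Fix $m\le K-1$ and constants $c_l\in[a_l,a_{l+1}]$ for $l<m$. Put
$$\Sigma=\{v\in\mathcal S_K:z_l=c_l\text{ for }l<m\}.$$
When $\prod_{l<m}(c_l-s)$ divides $P_q$, write $\widetilde P_q$ for the quotient. Let $T\Sigma$ be the space of such $q\in E_K$. The map $v\mapsto\widetilde P_v$ identifies $\Sigma$ affinely with the simplex belonging to the nodes $a_m,\dots,a_K$. Thus $\Sigma$ is convex, and its tangent space $T\Sigma$ has dimension $K-m$.

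**Lemma 2.** Let $f$ be an array with nodes $a$ and entries in $[f_*,f^*]$. Let $v\in\Sigma$ and $A=A_f(v)$. Then $A$ preserves $T\Sigma$. Moreover, there is $\lambda\in[c,C]$, continuous in $(f,v)$, such that
$$|\widetilde P_{Aq}(s)-\lambda\widetilde P_q(s)|\le C|s-z_m||q|\qquad(q\in T\Sigma,\ a_1\le s\le a_K).\tag{8}$$

*Proof.* Put $M_q(s)=\sum_iq_i/(a_i-s)$, and write $bq$ for the componentwise product. By (3),
$$M_{B_f(v)q}=\sum_{i\ne k}f_{ik}v_kq_i\Big(\frac1{a_i-s}-\frac1{a_k-s}\Big)=\sum_{i,k}\frac{(b_k-b_i)v_kq_i}{(a_i-s)(a_k-s)}=M_{bv}M_q-M_vM_{bq}.$$
For interior $v$ we have $M_v(z_l)=0$. So $B_f(v)$ is diagonal in the coordinates $(P_q(z_l))_l$ on $E_K$.

Define $q^l\in E_K$ by $P_{q^l}=\prod_{k\ne l}(z_k-s)$. These vectors are the coordinate directions, so $Aq^l=\lambda_lq^l$. Since $q^l$ is continuous and nonzero on the whole closed box, this relation extends to all $v\in\mathcal S_K$, with $\lambda_l$ continuous. By Lemma 1, $\lambda_l\in[c,C]$.

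Let $v\in\Sigma$ have distinct roots $z_m,\dots,z_{K-1}$. Then $q^m,\dots,q^{K-1}$ is a basis of $T\Sigma$, and $\widetilde P_{q^l}(z_m)=0$ for $l>m$. So $A$ preserves $T\Sigma$, and $\widetilde P_{Aq}-\lambda_m\widetilde P_q$ vanishes at $z_m$. Both facts extend to all of $\Sigma$ by density. This polynomial has coefficients of size $O(|q|)$, which proves (8). ∎

## 3. Rigidity of ancient solutions

Write $Q_R=(-R^2,0)\times B_R$. An *ancient solution* is a distributional solution on $(-\infty,0)\times\mathbb R^n$ whose gradient lies in $L^2(Q_R)$ for every $R$.

**Lemma 3.** Let $f(t,x)$ be a measurable field of arrays with nodes $a$ and entries in $[f_*,f^*]$. Let $v$ be a $\Sigma$-valued ancient solution of $\partial_tv=\operatorname{div}(A_f(v)\nabla v)$. Suppose $z:=z_m(v)\ge z_*$, where $a_m\le z_*<a_{m+1}$.

(i) There are $\delta,h_0>0$ such that, for all $R>0$ and $0<h\le h_0$,
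$$|\{z<z_*+2h\}\cap Q_{2R}|\le\delta|Q_{2R}|\quad\Longrightarrow\quad z\ge z_*+h\text{ in }Q_R .$$

(ii) If $|\{z=z_*\}\cap Q_R|>0$ for every $R>0$, then $z\equiv z_*$.

*Proof.* (i) Choose $h_0$ with $k_0=z_*+2h_0<a_{m+1}$. On $\Sigma\cap\{z\le k_0\}$, the number $z$ is a simple root of $\widetilde P_v$, and $\varpi=\prod_{l>m}(z_l-z)\ge c$. So $z$ is smooth there, and
$$Dz[q]=\widetilde P_q(z)/\varpi\qquad(q\in T\Sigma).$$
Differentiating again gives $|D^2z[q,q']|\le C(|Dz[q]||q'|+|Dz[q']||q|)$. With $\xi=Dz[q]$, (8) therefore yields
$$Dz[Aq]=\lambda\xi,\qquad |D^2z[q,Aq]|\le C|\xi||q| .\tag{9}$$

For $k\in[z_*,k_0]$, let $y=(k-z)_+$ and
$$\Phi(v)=-\mathbf 1_{\{z<k\}}\int_z^k(k-s)^2\widetilde P_v(s)\,ds .$$
In the integral, $-\widetilde P_v(s)$ is comparable to $s-z$. Hence $\Phi$ is comparable to $y^4$. Where $z<k$,
$$D\Phi[q]=-\int_z^k(k-s)^2\widetilde P_q(s)\,ds,\qquad D^2\Phi[q,q']=\varpi y^2Dz[q]\,Dz[q'] .$$
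Thus $\Phi\in C^2(\Sigma)$ and $D^2\Phi[q,Aq]\ge cy^2\xi^2$.

Let $H$ be the entropy of Lemma 1 for $K$ species. By (5) and (9),
$$D^2(y^4H)[q,Aq]\ge cy^4|q|^2-Cy^3|\xi||q|-Cy^2\xi^2\ge\tfrac c2y^4|q|^2-C'y^2\xi^2 .$$
For a small fixed $\epsilon_1>0$, the function $\Psi=\Phi+\epsilon_1y^4H$ is therefore comparable to $y^4$ and satisfies
$$D^2\Psi[q,Aq]\ge c(y^2\xi^2+y^4|q|^2),\qquad |D\Psi[Aq]|\le Cy^2(y|\xi|+y^2|q|).$$
The constants are independent of $k$. By (6) and Young's inequality, $w=(k-z)_+^2$ satisfies
$$\sup_t\int(\varphi w)^2+\iint|\nabla(\varphi w)|^2\le C\iint w^2(|\nabla\varphi|^2+|\varphi\varphi_t|)$$
for cutoffs $\varphi$ vanishing near the parabolic boundary of a cylinder.

We now run De Giorgi's iteration. By scaling, take $R=1$. Let $k_i=z_*+h(1+2^{-i})$ and $Y_i=|\{z<k_i\}\cap Q_{1+2^{-i}}|$. At level $k_i$ we have $w\le4h^2$ everywhere, and $w\ge4^{-i-1}h^2$ on $\{z<k_{i+1}\}$. The parabolic Sobolev inequality gives
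$$(4^{-i-1}h^2)^{2+4/n}Y_{i+1}\le C(4^ih^4Y_i)^{1+2/n}.$$
The powers of $h$ cancel, so $Y_{i+1}\le C^{i+1}Y_i^{1+2/n}$. Hence $Y_i\to0$ when $Y_0$ is small enough.

(ii) The function $\ell=\widetilde P_v(z_*)$ is linear in $v$ and comparable to $z-z_*$. By (8),
$$\partial_t\ell=\operatorname{div}(\lambda\nabla\ell+G),\qquad |G|\le C\ell|\nabla v| .$$
For $0<\epsilon<1/2$, put $L_\epsilon=\log(\ell+\epsilon)$ and $G_\epsilon=G/(\ell+\epsilon)$. Then $|G_\epsilon|\le C|\nabla v|$, and
$$\partial_tL_\epsilon\ge\operatorname{div}(\lambda\nabla L_\epsilon+G_\epsilon)+c|\nabla L_\epsilon|^2-C|\nabla v|^2 .\tag{10}$$
Testing with $\varphi^2$, $\varphi\in C_c^\infty$, gives $\iint\varphi^2|\nabla L_\epsilon|^2\le C_\varphi|\log\epsilon|$.

As $\epsilon\to0$, the functions $L_\epsilon/\log\epsilon$ converge boundedly to $\mathbf 1_{\{\ell=0\}}$, and their gradients tend to zero in $L^2_{\rm loc}$. So this indicator depends only on $t$. Dividing (10) by $\log\epsilon<0$ and passing to the limit shows that it is nonincreasing. By hypothesis it equals $1$ at times arbitrarily close to $0$. Hence it equals $1$ almost everywhere. ∎

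Now fix a law $f$ of Loewner type. Let $\mathcal A$ be the set of $\mathcal S$-valued ancient solutions of $\partial_tu=\operatorname{div}(A(u)\nabla u)$, with the topology of $L^2$ convergence on every $Q_R$. By (7) and the Aubin–Lions lemma, $\mathcal A$ is compact.

Call $\mathcal B\subset\mathcal A$ *invariant* if it is nonempty, closed, and preserved by all rescalings $u\mapsto u(R^2t,Rx)$.

**Proposition 4.** Every invariant set contains a constant.

*Proof.* Call $I\subset\{1,\dots,N\}$ *isolated for $\mathcal B$* if there is a constant $\theta$ such that every $u\in\mathcal B$ satisfies
$$\sum_{i\in I}u_i=\theta,\qquad\sum_{i\in I}j_i=0,\qquad-\nabla u_i=\sum_{k\in I\setminus\{i\}}f_{ik}(u)(u_kj_i-u_ij_k)+\psi j_i\quad(i\in I).\tag{11}$$
Here $\psi\ge0$ is a bounded measurable function that may depend on $u$. The full index set is isolated, with $\psi=0$. It therefore suffices to prove the following claim by induction on $|I|$.

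*If $I$ is isolated for an invariant set $\mathcal B$, then the $u_i$, $i\in I$, are constant for all $u$ in some invariant subset of $\mathcal B$.*

This is clear if $|I|=1$ or $\theta=0$. Otherwise we use three steps.

*Step 1: grouping.* Take nonconstant nodes on $I$. Let $I_1,\dots,I_K$ be their level sets, and denote their values by $a_1<\dots<a_K$. Here $K\ge2$. By (3), $b$ is constant on each group. So for $i\in I_\mu$, $k\in I_\nu$ and $\mu\ne\nu$, the friction $f_{ik}=f^{\mu\nu}$ depends only on the two groups.

Put $v_\mu=\theta^{-1}\sum_{I_\mu}u_i$ and $J_\mu=\theta^{-1}\sum_{I_\mu}j_i$. Summing (11) over $I_\mu$, and using $\sum v_\nu=1$ and $\sum J_\nu=0$, we get
$$-\nabla v_\mu=\sum_{\nu\ne\mu}(\theta f^{\mu\nu}+\psi)(v_\nu J_\mu-v_\mu J_\nu).$$
The array $\theta f^{\mu\nu}+\psi$ has nodes $a$, with $b$ replaced by $\theta b+\psi a$. Thus $v$ solves a system of the kind in Lemma 3.

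*Step 2: making the roots constant.* Suppose $z_l(v)\equiv c_l$ for $l<m$ throughout $\mathcal B$. This is vacuous for $m=1$. Pick $u\in\mathcal B$ and let $z_*=\operatorname{ess\,inf}z_m(v)$. We show that some member of $\mathcal B$ has $z_m\equiv z_*$.

If $z_*=a_{m+1}$, then $u$ itself does. Otherwise fix $h\le h_0$. The conclusion of Lemma 3(i) fails for all large $R$, so
$$|\{z_m\le z_*+2h\}\cap Q_R|\ge\delta|Q_R|\tag{12}$$
for all large $R$. Let $\tilde u\in\mathcal B$ be an almost everywhere limit of $u(R_i^2t,R_ix)$, with $R_i\to\infty$. By the reverse Fatou lemma, $\tilde u$ satisfies (12) for every $R>0$ and every $h\le h_0$. It also satisfies $z_m\ge z_*$. Letting $h\to0$ and applying Lemma 3(ii) gives $z_m\equiv z_*$ for $\tilde u$.

The members of $\mathcal B$ with $z_m\equiv z_*$ thus form an invariant set. Replace $\mathcal B$ by that set and increase $m$. After $K-1$ steps, $v$ is one fixed constant throughout $\mathcal B$. Hence $J=0$.

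*Step 3: passing to the groups.* For $i\in I_\mu$, the terms of (11) with $k\notin I_\mu$ now sum to $\theta\sum_{\nu\ne\mu}f^{\mu\nu}v_\nu\,j_i$. So each $I_\mu$ is isolated, and it remains isolated for every subset of $\mathcal B$. Apply the induction hypothesis to $I_1,\dots,I_K$ in turn. ∎

## 4. A Hölder estimate that survives perturbation

**Proposition 5.** Let $A$ be the diffusion matrix of a law of Loewner type. There are $\epsilon_0,\gamma,C>0$ with the following property. Suppose $u:Q_2\to\mathcal S$ has $\nabla u\in L^2$, and
$$\partial_tu=\operatorname{div}F+g,\qquad|F-A(u)\nabla u|\le\epsilon|\nabla u|,\qquad|g|\le M,\tag{13}$$
with $\epsilon\le\epsilon_0$ and $M\le1$. Then $\|u\|_{C^{\gamma/2,\gamma}(Q_1)}\le C$.

*Proof.* Let $(u)_\rho$ be the mean of $u$ over $Q_\rho$, and put
$$\mathcal E(\rho)=\Big(\frac1{|Q_\rho|}\iint_{Q_\rho}|u-(u)_\rho|^2\Big)^{1/2},\qquad\mathcal D(\rho)=\mathcal E(\rho)+\rho\sqrt M .$$
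Rescaling $Q_\rho$ to $Q_1$ preserves $\epsilon$ and replaces $M$ by $\rho^2M$.

*Step 1. There are $\theta,\delta\in(0,1/4)$ such that $\epsilon\le\delta$ and $\mathcal D(\rho)\le\delta$ imply $\mathcal D(\theta\rho)\le\mathcal D(\rho)/2$.*

Consider a solution of $\partial_tw=A(\bar u)\Delta w$ in $Q_1$ with mean square at most $1$, where $\bar u\in\mathcal S$ is constant. By (5), this system is strongly parabolic for the inner product $D^2H(\bar u)$. Interior estimates give $\mathcal E_w(\theta)\le C_0\theta$, uniformly in $\bar u$. Fix $\theta$ with $(C_0+1)\theta<1/2$.

If no $\delta$ works, we find counterexamples $u_k$ with $\rho=1$, $\epsilon_k\to0$ and $\mathcal D_k(1)\to0$. Put $w_k=(u_k-(u_k)_1)/\mathcal D_k(1)$. Its source term is bounded by $M_k/\mathcal D_k(1)\le\mathcal D_k(1)$.

By (7) and Aubin–Lions, a subsequence of $w_k$ converges in $L^2(Q_s)$ for every $s<1$, with weakly convergent gradients. We may also assume that $u_k$ tends to a constant $\bar u$ almost everywhere. The limit $w$ then solves the constant-coefficient system. Hence
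$$\limsup_k\mathcal D_k(\theta)/\mathcal D_k(1)\le(C_0+1)\theta<1/2,$$
a contradiction.

*Step 2. There are $\epsilon_0\le\delta$ and $\rho_0>0$ such that $\epsilon\le\epsilon_0$ implies $\mathcal D(\rho)\le\delta$ for some $\rho\in[\rho_0,1]$.*

Otherwise there are $u_k$ with $\epsilon_k\to0$ and $\mathcal D_k>\delta$ on $[k^{-2},1]$. The rescaled functions $u_k(t/k^2,x/k)$ have sources bounded by $k^{-2}$. They satisfy $\mathcal E(\rho)>\delta-\rho/k$ for $1/k\le\rho\le k$.

By (7), a subsequence converges to a member of
$$\{u\in\mathcal A:\mathcal E(\rho)\ge\delta\text{ for all }\rho>0\}.$$
This set is therefore invariant. It contains no constant, contradicting Proposition 4.

The two steps give $\mathcal E(\rho)\le C\rho^\gamma$ for $\rho\le1$, where $\theta^\gamma=1/2$. The same holds for cylinders with vertex at any point of $Q_1$. Campanato's criterion completes the proof. ∎

## 5. Proof of Theorem A

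We quote two standard results.

**(S) Schauder estimates** ([14, Chapter VII], [15]; see also [1, Appendix C]). Consider a bounded weak solution of $\partial_tv=\operatorname{div}(\mathsf A(t,x)\nabla v)+g$ in a cylinder intersected with $\mathbb R\times\Omega$, with zero flux on $\partial\Omega$. Assume $\mathsf A$ is uniformly positive definite for a fixed inner product. Let $0<\beta<\gamma\le\alpha$ and $k\in\{0,1\}$. Then bounds for $\mathsf A,g$ in $C^{(k+\gamma)/2,k+\gamma}$ and for $v$ in $L^\infty$ give a bound for $v$ in $C^{(k+1+\beta)/2,k+1+\beta}$ on a smaller cylinder, up to $\partial\Omega$.

**(L) Local well-posedness** ([16, Chapter 5]; for the Neumann systems used here see [8] and [1, §2.4]). Let $A$ and $r$ be $C^2$ on a neighbourhood of $\mathcal S$ in its affine hull, with the spectrum of $A$ in the open right half-plane. Each datum in $X_p$ with values in that neighbourhood has a unique maximal strong solution with values there. On compact subintervals of its existence interval, the solution depends continuously on the datum.

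By Lemma 1, (L) applies to every $C^2$ law.

**Lemma 6.** The following hold for every $C^2$ law.

(i) A weak solution that is locally Hölder continuous on $(0,T)\times\overline\Omega$ is classical there. If $u_i(t_0)\not\equiv0$, then $u_i>0$ on $(t_0,T)\times\overline\Omega$.

(ii) Strong solutions with $\mathcal S$-valued data stay in $\mathcal S$.

(iii) Two weak solutions $u,v$ as in (i) with the same datum coincide if $\|\nabla v\|_\infty\in L^2_{\rm loc}([0,T))$.

*Proof.* (i) Near $(t_0,x_0)$, the matrix $A(u)$ is positive definite for the inner product $D^2H(u(t_0,x_0))$. Applying (S) twice shows that $u$ is classical.

Set $f_{ii}=1$ and $\alpha_i=(\sum_kf_{ik}u_k)^{-1}$. Then (1) gives $j_i=-\alpha_i\nabla u_i+u_i\alpha_i\sum_kf_{ik}j_k$. Also $r_i(u)\ge-Cu_i$. On compact intervals of positive times it follows that
$$\partial_tu_i\ge\alpha_i\Delta u_i-C|\nabla u_i|-Cu_i,\qquad\partial_\nu u_i=0 .$$
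The strong maximum principle and Hopf's lemma give positivity.

(ii) For strictly positive data, the same argument excludes a first contact with $\partial\mathcal S$. General data are limits of $(1-\epsilon)u^0+\epsilon\mathbf 1/N$, and (L) applies.

(iii) We use relative entropy, as in [7]. Put $w=u-v$ and $Z=DH(u)-DH(v)-D^2H(v)w$. Then
$$\partial_tH(u|v)=(DH(u)-DH(v))\cdot\partial_tw+Z\cdot\partial_tv .$$
Taylor's formula gives $|Z|\le C|w|^2$ and $|\nabla Z|\le C(|w||\nabla w|+|w|^2|\nabla v|)$. Up to errors $O(|w||\nabla v|)$, the gradient of $DH(u)-DH(v)$ equals $D^2H(u)\nabla w$, and $A(u)\nabla u-A(v)\nabla v$ equals $A(u)\nabla w$.

Integration by parts, (5) and Young's inequality now give
$$\frac d{dt}\int_\Omega H(u|v)\le C(1+\|\nabla v\|_\infty^2)\int_\Omega H(u|v).$$
Gronwall's lemma concludes the proof. ∎

**Proof of (a).** Let $A^0$ and $\epsilon_0$ belong to $f^0$. Choose $\varepsilon$ so small that $\|A-A^0\|_\infty\le\epsilon_0/2$. After rescaling a sufficiently small interior cylinder, a weak solution satisfies (13) for $A^0$, with $M\le1$.

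Near a boundary point, rotate coordinates so that $\Omega=\{x_n>\phi(x')\}$ with $|\nabla\phi|$ small. The change of variables $(x',x_n)\mapsto(x',x_n-\phi(x'))$ has Jacobian one. It yields $\partial_tu=\operatorname{div}F+g$ in a half-cylinder, with zero normal flux and
$$|F-A^0(u)\nabla u|\le(\epsilon_0/2+C\|\nabla\phi\|_\infty)|\nabla u|\le\epsilon_0|\nabla u| .$$
Reflect the normal component of $F$ oddly, and reflect $u$, $g$ and the other components of $F$ evenly. By the no-flux weak formulation, the equation holds across the flat face. The inequality is preserved because $A^0$ acts only on the species index.

So Proposition 5 applies at every $(t,x)\in(0,T)\times\overline\Omega$, on the scale $c\min\{\sqrt t,1\}$. Apply (S) twice on a fixed fraction of that scale, as in Lemma 6(i). Scaling back gives (a).

**Proof of (b).** Let $u^0\in X_p$. By Lemma 6(ii), its strong solution is a weak solution. If its maximal time were finite, (a) would make $u(t)$ converge in $C^2(\overline\Omega)$, hence in $X_p$. Then (L) would extend it. So the solution is global.

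For measurable $u^0$, take smooth $\mathcal S$-valued approximations in $L^2$ that are constant near $\partial\Omega$. By (7) with $\varphi=1$, their solutions are bounded in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)')$ for each $T$. A subsequence converges to a global weak solution with datum $u^0$.

Now let $u^0\in C^\sigma(\overline\Omega)$, $0<\sigma<1$, and let $u$ be any weak solution. Fix $x_0\in\Omega$ and a small $t_1>0$. Use (7) on $\Omega$, with $\bar u=u^0(x_0)$ and $\varphi^2=e^{-|x-x_0|/\sqrt{t_1}}$. Gronwall's lemma on $(0,t_1)$ gives
$$\int_\Omega\varphi^2|u(t_1)-\bar u|^2\le C\int_\Omega\varphi^2(|u^0-\bar u|^2+t_1^2)\le Ct_1^{n/2+\sigma}.$$
Rescale $\Omega\cap B_{\sqrt{t_1}}(x_0)$ to unit size. There $u(t_1)-\bar u$ has $L^2$ norm $O(t_1^{\sigma/2})$ and, by (a), $C^2$ norm $O(1)$. Interpolation gives
$$|\nabla u(t_1,x_0)|\le Ct_1^{-1/2+\sigma/(n+4)}.$$
This bound is square integrable in time, so Lemma 6(iii) gives uniqueness.

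**Proof of (c).** Positivity is Lemma 6(i). If $r=0$, the mean $\bar u$ is conserved. Inequality (7) with $\varphi=1$ and Poincaré's inequality give exponential decay in $L^2$. Interpolation with (a) gives decay in $C^2$. ∎

The remaining conclusions of [1, Theorem 1.1] follow. For strictly positive data in $X_p$, continuity, positivity and convergence keep $u$ in a compact subset of the open simplex. The relative mixing entropy is at most $\sum_i\|u_i-\bar u_i\|_2^2/\bar u_i$, so it decays exponentially.

## 6. A spiralling ternary solution

We first construct a singular solution of a scalar equation with a complex diffusivity. We then realize that diffusivity by a Darken law.

**Lemma 7.** Let $0<\vartheta<1/10$. There are $\omega>0$ and nowhere vanishing complex functions $U,\mathsf d$ on $[0,\infty)$, smooth as functions of $s^2$, such that
$$s^{1-n}(s^{n-1}\mathsf d\,U')'=\tfrac12(sU'-i\omega U),\qquad U(0)=\tfrac14 .\tag{14}$$
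They have the following properties:

- $|\arg\mathsf d|<3\vartheta$, and $\mathsf d=1$ for large $s$.
- The function $\kappa=sU'/U$ is bounded.
- The function $\hat\kappa=\kappa/s^2$ is smooth in $s^2$, and $\operatorname{Re}\hat\kappa<0$ on $[0,\infty)$.

*Proof.* Let a dot denote differentiation in $\tau=\log s$. Given a path $\zeta:\mathbb R\to\mathbb C\setminus\{0,1\}$, define
$$\kappa=\frac{\dot\zeta+n\zeta+i\omega}{1-\zeta},\qquad\dot U=\kappa U,\qquad\mathsf d=\frac{s^2\zeta}{2\kappa}.\tag{15}$$
Then $\mathsf dU'=s\zeta U/2$. So the left side of (14) is $\frac12(n\zeta+\dot\zeta+\zeta\kappa)U=\frac12(\kappa-i\omega)U$, and the differential equation holds.

Call $(\zeta,\dot\zeta)$ *admissible* if
$$\operatorname{Re}\kappa<0,\qquad|\arg(\kappa/\zeta)|<3\vartheta .$$
This condition is open, does not involve $\tau$, and is convex in $\dot\zeta$ for fixed $\zeta$.

Choose $\omega$ so small that $|\zeta|<1$ and $|\arg(1-\zeta)|<\vartheta/2$ on the disc $|\zeta|\le2\omega e^{\pi\cot\vartheta}$. We build an admissible path in this disc from four pieces.

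*First piece.* For $\tau\le0$, take $\zeta=-\frac{i\omega}n(1+s^2)$. Then
$$\hat\kappa=\frac{\omega(n+2)}n\cdot\frac{-i}{1+i|\zeta|}.$$
This is smooth in $s^2$ and has negative real part, including at $s=0$. Also $\arg(\kappa/\zeta)=-\arg(1-\zeta)$, so the piece is admissible.

*Second piece.* Follow the spiral $\zeta=-\frac{2i\omega}n\exp(Me^{-i\vartheta}\tau)$ while $\arg\zeta$ decreases from $3\pi/2$ to $\pi/2+2\vartheta$. Its trace lies in the disc and does not depend on $M>0$. We have
$$\frac\kappa\zeta=\frac{Me^{-i\vartheta}+n+i\omega/\zeta}{1-\zeta}.$$
For large $M$, the argument of this quotient lies in $(-2\vartheta,0)$. Hence $\arg\kappa\in(\pi/2,3\pi/2)$, and the piece is admissible.

*Last piece.* For $\mathsf d=1$, (14) is Kummer's equation in $y=s^2/4$, with parameters $a=-i\omega/2$ and $b=n/2$. Tricomi's solution has the expansion $y^{-a}(1-a(a-b+1)/y+O(y^{-2}))$, which may be differentiated [18, §13.7]. For this solution,
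$$\kappa=i\omega+\frac{2i\omega(i\omega+n-2)}{s^2}+O(s^{-4}),\qquad\zeta=\frac{2\kappa}{s^2}.$$
Thus $\operatorname{Re}\kappa=-2\omega^2s^{-2}+O(s^{-4})$. For large $s$ this path is admissible. It lies in the disc and in the convex sector
$$\mathcal C=\{\zeta\ne0:\pi/2\le\arg\zeta\le\pi/2+2\vartheta\}.$$

*Third piece.* Join the end of the spiral to the start of the last piece by a segment in $\mathcal C$. At zero speed, $\kappa=(n\zeta+i\omega)/(1-\zeta)$. The numerator lies in $\mathcal C$, and $0<-\arg(1-\zeta)<\vartheta/2$. So $\arg\kappa\in(\pi/2,\pi/2+5\vartheta/2)$, and zero speed is admissible at every point of the segment. By compactness, so is a small constant speed.

Translate the first three pieces in $\tau$ so that the four pieces join continuously. Smooth each corner by mollifying in a small neighbourhood of it. The new positions are close to the corner, and the new velocities are close to convex combinations of the two one-sided velocities. Admissibility is therefore preserved.

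Finally, put $U=\frac14\exp\int_{-\infty}^\tau\kappa$ and define $\mathsf d$ by (15). ∎

Put
$$u^*(t,x)=(-t)^{i\omega/2}\,U\big(|x|/\sqrt{-t}\big),\qquad t<0 .$$
This function is smooth, and
$$\partial_tu^*=\operatorname{div}(\mathsf d\nabla u^*),\qquad\nabla u^*=\hat\kappa u^*\frac{x}{-t},\qquad|\nabla u^*|\le\frac C{|x|}.\tag{16}$$
Since $d|U|/d(s^2)=\frac12|U|\operatorname{Re}\hat\kappa<0$, the modulus $|U|$ decreases from $1/4$ to a limit $\rho_\infty$. Moreover, $s^2$ is a smooth function of $|U|\in(\rho_\infty,1/4]$. We may therefore regard $\mathsf d$ and $\hat\kappa$ as smooth functions of the state $u^*$.

**The Darken law.** Identify the plane containing $\mathcal S_3$ isometrically with $\mathbb C$, with the barycentre at $0$. This also identifies $E_3$ with $\mathbb C$. The inradius of $\mathcal S_3$ is $1/\sqrt6$, so the disc $|u|\le1/3$ lies in the open simplex.

For $u$ in this disc and $q\in E_3\setminus\{0\}$, the linear map
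$$\mathbb R^3\ni\Gamma\mapsto\sum_k\Gamma_kq_k(\mathbf e_k-u)\in E_3$$
sends $\mathbf 1$ to $q$. It is onto, because at least two $q_k$ are nonzero and any two of the vectors $\mathbf e_k-u$ are independent. Let $\Gamma(u,q)$ be the preimage of $iq$ of least norm. It is smooth and homogeneous of degree zero in $q$, hence bounded by an absolute constant.

On $\rho_\infty<|u|\le1/4$, define
$$d(u)=(\operatorname{Re}\mathsf d)\,\mathbf 1+(\operatorname{Im}\mathsf d)\,\Gamma(u,\hat\kappa u).$$
By (2), $A(u)q=\mathsf dq$ for every real multiple $q$ of $\hat\kappa u$. So (16) gives
$$\partial_tu^*=\operatorname{div}(A(u^*)\nabla u^*).$$

For small $\vartheta$, the vector $d(u)$ lies in the open convex cone $\{d>0:\max d_i<(1+\eta)\min d_i\}$. It equals $\mathbf 1$ near $|u|=\rho_\infty$, so we extend it by $\mathbf 1$ to the inner disc. Extend it smoothly across $|u|=1/4$, and interpolate to $\mathbf 1$ inside the cone with a cutoff.

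This gives a smooth law on $\mathcal S_3$ with the ratio bound of Theorem B. For some $\rho_1\in(\rho_\infty,1/4)$,
$$A(u)=\mathrm{Id}\qquad(|u|\le\rho_1).\tag{17}$$
We may assume $\eta$ is small. Then $A(u)=d_1(u)(\mathrm{Id}+O(\eta))$ is uniformly positive definite.

## 7. Blow-up in a bounded domain

We now correct $u^*$ so that it satisfies the boundary condition and keeps its singularity. The correction has finitely many unstable modes, which we control through the initial value.

Let $\Lambda=e^{2\pi/\omega}$, so that $u^*(\Lambda^2t,\Lambda x)=u^*(t,x)$. Choose $R>0$ and $\delta\in(0,1/12)$ with $|U(R)|\le\rho_1-\delta$. Put
$$\mathcal K=\{-1\le t<0,\ |x|\le R\sqrt{-t}\},\qquad\mathcal K_0=\mathcal K\cap\{t\le-\Lambda^{-2}\}.$$
For $|w|<\delta$, write
$$A(u^*+w)\nabla(u^*+w)=A(u^*)\nabla u^*+\nabla w+\mathcal Lw+\mathcal N(w),$$
where
$$\mathcal Lw=(A(u^*)-\mathrm{Id})\nabla w+DA(u^*)[w]\nabla u^*,$$
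$$\mathcal N(w)=\big(A(u^*+w)-A(u^*)\big)\nabla w+\big(A(u^*+w)-A(u^*)-DA(u^*)[w]\big)\nabla u^* .$$
By (17), both terms vanish outside $\mathcal K$.

For functions $w$, fluxes $g$ and integers $k\ge0$, define
$$w_k(t,x)=w(\Lambda^{-2k}t,\Lambda^{-k}x),\qquad g_k(t,x)=\Lambda^{-k}g(\Lambda^{-2k}t,\Lambda^{-k}x).$$
For an exponent $\mu\in(0,1)$ chosen below, put
$$\|w\|_{\mathcal K}=\sup_k\Lambda^{\mu k}\big(\|w_k\|_{L^\infty(\mathcal K_0)}+\|\nabla w_k\|_{L^p(\mathcal K_0)}\big),\qquad\|g\|_Y=\sup_k\Lambda^{\mu k}\|g_k\|_{L^p(\mathcal K_0)} .$$
Let $Y$ be the Banach space of fluxes that vanish outside $\mathcal K$ and have finite norm. Since $u_k^*=u^*$ is smooth on $\mathcal K_0$, for small $w,\tilde w$ we have
$$\|\mathcal Lw\|_Y\le C\|w\|_{\mathcal K},\qquad\|\mathcal N(w)-\mathcal N(\tilde w)\|_Y\le C(\|w\|_{\mathcal K}+\|\tilde w\|_{\mathcal K})\|w-\tilde w\|_{\mathcal K}.\tag{18}$$

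We use the local $L^p$ estimate for strongly parabolic divergence-form systems with smooth coefficients and right side $\operatorname{div}g$ [17]. For $p>n+2$, it bounds $\|\nabla v\|_{L^p}$ and a Hölder norm of $v$ on a cylinder by $C(\|v\|_{L^2}+\|g\|_{L^p})$ on a larger cylinder. It holds up to the initial time if the $C^2$ norm of the datum is added.

**Lemma 8.** There are $\mu\in(0,1)$ and a linear map $Y\ni g\mapsto v$ such that
$$\partial_tv=\operatorname{div}(\nabla v+\mathcal Lv+g)\quad\text{in }(-1,0)\times\mathbb R^n.\tag{19}$$
The function $v$ is locally Hölder continuous, $v(-1)\in C_c^\infty$, and
$$\|v\|_{\mathcal K}+\|v\|_\infty+\sup_{|x|\ge R+1}|\nabla v|\le C\|g\|_Y .$$

*Proof.* Let $X=L^2(\mathbb R^n,e^{-|x|}dx;E_3)$. On $[-1,-\Lambda^{-2}]$, the system (19) is strongly parabolic, has smooth coefficients, and is the heat equation for $|x|>R$. Weighted energy estimates show that it is well posed in $X$. For $g=0$, they also bound the final value in $H^1(e^{-|x|}dx)$ by the $X$-norm of the initial value.

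Consequently the operator
$$\mathcal T:v(-1)\mapsto v(-\Lambda^{-2},\cdot/\Lambda)\qquad(g=0)$$
maps $X$ boundedly into $H^1(e^{-|x|/\Lambda}dx)$. That space embeds compactly in $X$ because $\Lambda>1$. So $\mathcal T$ is compact.

Choose $\mu\in(0,1)$ such that $\mathcal T$ has no spectrum on the circle of radius $\Lambda^{-\mu}$. Let $\Pi$ be the finite-rank spectral projection for the exterior of that circle. By density, there is a finite-dimensional space $Z\subset C_c^\infty$ that $\Pi$ maps isomorphically onto $\Pi X$.

For a solution of (19), each $v_k$ solves the same system with flux $g_k$. So $W_k=v_k(-1)$ satisfies
$$W_{k+1}=\mathcal TW_k+G_k,\qquad\|G_k\|_X\le C\Lambda^{-\mu k}\|g\|_Y,$$
where $G_k$ depends linearly on $g_k$. Choose the initial value $W_0\in Z$ with
$$\Pi W_0=-\sum_{l\ge0}\mathcal T^{-l-1}\Pi G_l,$$
the inverse being taken on $\Pi X$. Then
$$\Pi W_k=-\sum_{l\ge k}\mathcal T^{k-l-1}\Pi G_l,\qquad(1-\Pi)W_k=\mathcal T^k(1-\Pi)W_0+\sum_{l<k}\mathcal T^{k-l-1}(1-\Pi)G_l .$$
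The spectral gap bounds these sums by geometric series, giving $\|W_k\|_X\le C\Lambda^{-\mu k}\|g\|_Y$.

The energy estimate gives the same bound for $v_k(t)$ on $[-1,-\Lambda^{-2}]$. Apply the local $L^p$ estimate on two consecutive time slabs when $k\ge1$, and use $W_0\in Z$ when $k=0$. This bounds $\|v\|_{\mathcal K}$.

Outside $\mathcal K$, the function $v$ solves the heat equation. On compact time intervals it grows at most exponentially in $x$. The maximum principle therefore bounds $\|v\|_\infty$ by $C(\|W_0\|_\infty+\sup_{\mathcal K}|v|)$. Local estimates for the heat equation then bound $\nabla v$ for $|x|\ge R+1$. ∎

**Proof of Theorem B.** First let $N=3$, and translate so that $x_0=0$. Take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $0$. We work in the dilated domain $L\Omega$, with $L$ so large that $\chi_L=\chi(\cdot/L)$ equals $1$ on $B_{R+1}$.

Given $g\in Y$, let $v$ be as in Lemma 8. Let $\tilde h$ solve
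$$\partial_t\tilde h-\Delta\tilde h=2\nabla\chi_L\cdot\nabla(u^*+v)+(\Delta\chi_L)(u^*+v),\qquad\partial_\nu\tilde h=0,\qquad\tilde h(-1)=0 .$$
By (16) and Lemma 8, the right side is bounded by $C(1+\|g\|_Y)/L$, with $C$ independent of $L$. The maximum principle gives the same bound for $\tilde h$. The right side vanishes on $B_{R+1}$, so interior estimates give this bound also for $\nabla\tilde h$ and $\partial_t\tilde h$ on $[-1,0]\times B_R$.

Put $h=\tilde h-\tilde h(0,0)$. On $\mathcal K$ we have $|h|\le C\sqrt{-t}\,(1+\|g\|_Y)/L$. Since $\mu<1$,
$$\|h\|_{\mathcal K}+\|h\|_\infty\le C(1+\|g\|_Y)/L .$$
The map $g\mapsto h$ is affine, with Lipschitz constant $C/L$ in these norms.

Consider the map
$$g\mapsto\mathcal Lh+\mathcal N(v+h)$$
on the ball $\|g\|_Y\le L^{-1/2}$. By (18), its values have norm at most $C/L$, and its Lipschitz constant is at most $CL^{-1/2}$. For large $L$ it has a fixed point, and $\|v\|_\infty+\|h\|_\infty<\delta$. For this fixed point, set
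$$u=\chi_L(u^*+v)+h .$$

We check that $u$ solves the Darken system.

- For $|x|<R+1$, we have $u=u^*+w$ with $w=v+h$. The fixed-point equation gives $\partial_tw=\operatorname{div}(\nabla w+\mathcal Lw+\mathcal N(w))$, as required.
- Outside $\mathcal K$, the function $u$ solves the heat equation, by the choice of $\tilde h$. There $|u|\le\rho_1$, so $A(u)=\mathrm{Id}$.
- Near the boundary, $u=h$, so the flux vanishes on $\partial(L\Omega)$.

We have $|u|\le1/3$ everywhere. The datum $u(-1)$ is smooth, and constant near the boundary.

By Lemma 6, $u$ is classical on $(-1,0)$ and agrees with the strong solution for as long as both exist. By (L), the strong solution therefore exists on all of $[-1,0)$.

On $\mathcal K$ we have $|u-u^*|\le C(-t)^{\mu/2}$. Hence
$$u(t,0)=\tfrac14(-t)^{i\omega/2}+o(1),$$
which has no limit as $t\uparrow0$. So $0$ is the maximal time. For a unit vector $e$,
$$|u(t,0)-u(t,R\sqrt{-t}\,e)|\to|U(0)-U(R)|>0,$$
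which gives the lower bound for the gradient. The function $u(L^2t-1,Lx)$ is the required solution on $\Omega$, with $T=L^{-2}$.

For $N>3$, split the third species into $N-2$ equal parts. Give each part the diffusivity $d_3$, and evaluate all diffusivities at $(u_1,u_2,1-u_1-u_2)$. By (2), the split solution solves the $N$-species system. ∎

**Proof of Corollary C.** If $\dim V\le2$, every law with values in $V$ has the form $d=\sigma(u)\mathbf 1+\tau(u)\delta$ for a fixed vector $\delta$. It is of Loewner type, and Theorem A applies.

If $\dim V\ge3$, relabel the species so that the projection of $V$ onto the first three coordinates is onto. Choose a linear right inverse $\iota:\mathbb R^3\to V$ with $\iota\mathbf 1=\mathbf 1$. Let $d$ be the ternary law of Theorem B. For small $\eta$, the $V$-valued law
$$u\mapsto\iota\,d(u_1,u_2,1-u_1-u_2)$$
is positive, because $d=d_1(\mathbf 1+O(\eta))$. By (2), the ternary solution extended by $u_4=\dots=u_N=0$ is a strong solution for this law. It blows up in finite time. ∎
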